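\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\B{\mathbb B}

\title{On the periodicity of densest packings of convex bodies in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a planar convex body, real-analytic and arbitrarily close to the disc, such that no densest packing and no thinnest covering by congruent copies of it is invariant under a non-zero translation.
This gives a negative answer to the question whether optimal arrangements of a convex body can always be chosen periodic.
We also obtain polygonal examples with density arbitrarily close to $1$, and we show that no algorithm decides whether a rational convex polygon packs the plane with a given rational density.
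\end{abstract}
\maketitle

\section{Introduction}
Let $K\subseteq\R^2$ be a convex body and let $|K|$ be its area.
An \emph{arrangement} of $K$ is a locally finite family of congruent copies of $K$.
It is a \emph{packing} if its members have disjoint interiors, and a \emph{covering} if their union is the plane.
If $\nu(R)$ members lie in the disc of radius $R$ about the origin, the upper and lower \emph{densities} of the arrangement are the upper and lower limits of $\nu(R)|K|/(\pi R^2)$ as $R\to\infty$.

The packing density $\delta(K)$ is the largest upper density of a packing, and the covering density $\vartheta(K)$ is the smallest lower density of a covering.
Both extrema are attained \cite{Groemer}, and the arrangements attaining them are called \emph{densest packings} and \emph{thinnest coverings}.
A \emph{period} of an arrangement is a non-zero vector whose translation maps the arrangement onto itself.
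The arrangement is \emph{periodic} if it has two independent periods.

Denote by $A(K)$ the least area of a convex polygon with at most six sides that contains $K$.
The basic result of the planar theory is due to L.~Fejes T\'oth.

\begin{theorem}[\cite{LFT}]
\label{res_classical}
Every convex body $K\subseteq\R^2$ satisfies $\delta(K)\leq |K|/A(K)$.
If $K$ is centrally symmetric, this bound is attained by a lattice packing.
\end{theorem}

Without symmetry, lattices are no longer sufficient, as the triangle shows.
The next candidates are the double-lattice packings of G.~and W.~Kuperberg \cite{KK}, which are still periodic.
They are locally optimal for generic convex polygons \cite{KallusKusner}, and optimal for the regular pentagon \cite{HalesKusner}.
Some convex polygons tile the plane only in more complicated ways.
Nevertheless, by Rao's computer-assisted classification \cite{Rao}, a convex polygon that tiles the plane also tiles it periodically.
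This leads to a long-standing problem (see \cite[Chapter 1]{BMP} and \cite{Handbook} for the background).

\begin{question}
\label{thequestion}
Does every convex body have a periodic densest packing?
Does it have a periodic thinnest covering?
\end{question}

For non-convex sets the answer is negative.
Schmitt \cite{Schmitt} constructed star-shaped planar sets with no periodic densest packing, and Smith, Myers, Kaplan and Goodman-Strauss \cite{hat} found a non-convex polygon that tiles the plane, but only non-periodically.
In $\R^3$ the convex Schmitt--Conway--Danzer tile is an example provided that mirror images are forbidden (see \cite{Handbook}).
As far as we know, no convex example has been found in the plane, with or without mirror images.
Our main result settles both parts of Question \ref{thequestion}, and it excludes even a single period.

\begin{theorem}
\label{res_main}
There is a convex body $K\subseteq\R^2$ such that no densest packing of $K$ and no thinnest covering by $K$ has a period.
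The body can be chosen with positive curvature, with a trigonometric polynomial as support function, and as close to the unit disc in $C^\infty$ as we wish.
\end{theorem}

By Rao's theorem a convex tile cannot behave in this way.
However, there are examples as close to being tiles as we please.

\begin{theorem}
\label{res_polygons}
For every $\eta>0$ there are convex polygons $L$ and $L'$, each with at most $6408$ sides, such that
\[\delta(L)>1-\eta,\qquad \vartheta(L')<1+\eta,\]
and no densest packing of $L$ and no thinnest covering by $L'$ has a period.
\end{theorem}

The construction can imitate an arbitrary set of Wang tiles, and this has the following consequence.

\begin{theorem}
\label{res_undecidable}
There is no algorithm that decides, given a convex polygon $L$ with rational vertices and a rational number $q$, whether $\delta(L)\geq q$.
The same holds for the inequality $\vartheta(L)\leq q$.
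\end{theorem}

The optimal arrangements that we exhibit use no reflections, so the three theorems remain true when mirror images are forbidden.

We use a high-frequency perturbation, as in Haddad's work on convolution bodies \cite{Haddad}.
He perturbs the disc to the body with radial function $1+t\cos^2(m\theta)$.
The frequency $m$ is taken large and in resonance with an angle dictated by the problem, which fixes the sign of a second variation, and only afterwards is $t$ taken small.
We apply a similar perturbation to the support function, in resonance with the angle $\pi/3$.

\begin{definition}
\label{def_Kt}
For $N\geq1$, $m=3N$ and $0<t<1/(2m^2)$, let $K_t$ be the convex body with support function
\[h_t(\theta)=1+t\sin^2(m\theta).\]
\end{definition}

The disc has a circle of smallest circumscribed hexagons.
The oscillation breaks this circle into $N$ hexagons, each with a positive definite second variation.
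A further, much smaller perturbation then lets us prescribe the shapes of these $N$ hexagons independently.
Since the frequency is at our disposal, $N$ can be large enough for them to form an aperiodic set of tiles.
The orientation of each copy of $K$ decides which tile it stands for.

The plan of making a single set imitate several tiles goes back to Schmitt \cite{Schmitt}.
Encoding the colours of Wang tiles by deformations of the sides is classical, and aperiodic sets of convex polygons were found by Ammann (see \cite{GS}).
Here we need such a set made of almost regular hexagons with exactly the same area.

Our argument relies on the bound in Theorem \ref{res_classical}, and it leaves the higher-dimensional case open.

\begin{question}
For $n\geq3$, is there a convex body in $\R^n$ with no periodic densest packing, when all isometries are allowed?
\end{question}

Section \ref{sec_notation} fixes the notation.
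In Section \ref{sec_preliminary} we study the equality cases of the hexagon bounds for bodies close to the disc.
In Section \ref{sec_tiles} we convert Wang tiles into hexagons of equal area.
In Section \ref{sec_second_order} we compute the second variations at $K_t$ and prove Theorem \ref{res_main}.
In Section \ref{sec_limit} we let the frequency grow and obtain Theorems \ref{res_polygons} and \ref{res_undecidable}.

\section{Notation}
\label{sec_notation}
We write $B(x,r)$ for the closed disc of center $x$ and radius $r$, $\B=B(0,1)$, and $u(\theta)=(\cos\theta,\sin\theta)$.
Support and radial functions are regarded as functions of $\theta$.
A smooth $2\pi$-periodic function $h$ with $h+h''>0$ is the support function of a smooth convex body.
Its boundary point with outer normal $u(\theta)$ is $h(\theta)u(\theta)+h'(\theta)u'(\theta)$, and the radius of curvature there is $h(\theta)+h''(\theta)$.
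In particular Definition \ref{def_Kt} makes sense, because $h_t+h_t''\geq1-2tm^2$.

Let $I(K)$ be the largest area of a convex polygon with at most six sides contained in $K$.
The polygons attaining $A(K)$ are the \emph{minimal hexagons} of $K$, and those attaining $I(K)$ are its \emph{maximal hexagons}.
A packing is \emph{tight} if one can choose a minimal hexagon of each member so that the chosen hexagons tile the plane.
Tight coverings are defined in the same way with maximal hexagons.

A convex body $L$ is \emph{$\eta$-round} if
\[(1-\eta)\B\subseteq L\subseteq(1+\eta)\B.\]
For each member $L_i$ of an arrangement of $L$ we fix an isometry from $L$ onto $L_i$, and we call the image $x_i$ of the origin the \emph{center} of $L_i$.
Members of a covering may be repeated.

A sequence of arrangements converges if, on every bounded region, the members converge one by one in the Hausdorff metric.
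By the Blaschke selection theorem, a sequence with locally bounded numbers of members has a convergent subsequence.
A period of an arrangement is also a period of every limit of its translates.

A \emph{Wang tile} is a square with coloured sides.
A tiling by a finite set $W$ of Wang tiles places a translate of one of them on each cell of a square grid, with equal colours along common sides.
The set $W$ is \emph{aperiodic} if it admits a tiling but no tiling with a period.
This is equivalent to admitting a tiling but no periodic tiling \cite[Chapter 11]{GS}.
We will use two facts:
\begin{itemize}
\item There is an aperiodic set of $11$ tiles with $4$ colours \cite{JR}.
\item No algorithm decides whether a finite set of Wang tiles admits a tiling \cite{Berger}.
\end{itemize}

The letter $C$ denotes absolute constants, whose value may change from line to line.

\section{Preliminary results}
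\label{sec_preliminary}

The proof of Theorem \ref{res_classical} rests on the following fact.

\begin{proposition}[\cite{LFT}, see also {\cite[Chapter 3]{PA}}]
\label{res_enclosing}
Suppose that $\nu$ convex bodies with disjoint interiors lie in a convex polygon $S$ with at most six sides.
Then they can be enclosed, one in each, in $\nu$ convex polygons contained in $S$, with disjoint interiors and with at most $6\nu$ sides in total.
\end{proposition}

We will take $S$ to be a square.
Consider an arrangement of an $\eta$-round body $L$ with $\eta<1$, and let $r>4$.
Averaging the number of centers over the translates of a square of side $r-4$ or $r+4$ gives two observations.
\begin{itemize}
\item[(a)] If the upper density is $D$, some square of side $r$ contains at least\linebreak $D(r-4)^2/|L|-1$ members.
\item[(b)] If the lower density is $D$, some square of side $r$ meets at most\linebreak $D(r+4)^2/|L|+1$ members.
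\end{itemize}

\begin{proposition}
\label{res_packing}
Let $L$ be $\eta$-round, with $\eta$ smaller than an absolute constant.
If a packing of $L$ has upper density $|L|/A(L)$, then some limit of its translates is a tight packing.
\end{proposition}
\begin{proof}
Put $A=A(L)$.
By (a), for each large $r$ there is a square $S$ of side $r$ containing exactly $\nu$ members, where $r^2-\nu A\leq Cr$.
Enclose these members in polygons $R_i$ as in Proposition \ref{res_enclosing}.
Let $k_i$ be the number of sides of $R_i$, and set
\[d_i=|R_i|+\frac{k_i-6}{8}-A.\]

If $k_i=6$ then $d_i\geq0$ by the definition of $A$.
For the other values of $k_i$ we use $|R_i|\geq(1-\eta)^2k_i\tan(\pi/k_i)$ and $A\leq(1+\eta)^2\,2\sqrt3$.
We have $2\sqrt3<3.47$, while
\[k\tan\frac\pi k+\frac{k-6}8>3.49\qquad\text{for }k\geq3,\ k\neq6.\]
This is a direct computation for $k\leq8$, and it follows from $k\tan(\pi/k)>\pi$ for $k\geq9$.
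Hence, for small $\eta$, $d_i\geq1/100$ whenever $k_i\neq6$.
Since $\sum k_i\leq6\nu$,
\begin{equation}
\label{eq_packing_defect}
\Big|S\setminus\bigcup R_i\Big|+\sum d_i\leq r^2-\nu A\leq Cr.
\end{equation}

Let $G$ be the union of the polygons with $d_i<1/100$.
These are hexagons of area less than $4$ that contain a disc of radius $1-\eta$, so their diameters are at most $C$.
Each remaining polygon satisfies $|R_i|\leq4+d_i\leq Cd_i$.
Therefore \eqref{eq_packing_defect} gives $|S\setminus G|\leq Cr$.

Fix an integer $\ell>100$ and average over the points $z\in S$ at distance more than $\ell+2$ from $\partial S$.
If $r$ is large enough, we find such a point with
\[|B(z,\ell)\setminus G|+\sum_{x_i\in B(z,\ell)}d_i\leq\frac{C\ell^2}{r}\leq\frac1\ell.\]
Translate $z$ to the origin, and let $\ell\to\infty$ along a subsequence for which the members and their polygons converge.
Each limit polygon has at most six sides, has area $A$, and contains the corresponding limit member, so it is a minimal hexagon of that member.
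The limit polygons form a locally finite family with disjoint interiors, and they cover almost every point.
Thus they tile the plane.
\end{proof}

The inequality in the next proposition is a theorem of G.~Fejes T\'oth \cite{GFT}.
We give a proof because we need the equality case.

\begin{proposition}
\label{res_covering}
Let $L$ be $\eta$-round, with $\eta$ smaller than an absolute constant.
Then $\vartheta(L)\geq|L|/I(L)$.
If a covering by $L$ has lower density $|L|/I(L)$, then some limit of its translates is a tight covering.
\end{proposition}
\begin{proof}
Put $I=I(L)$, so that $I\geq(1-\eta)^2\,3\sqrt3/2$.
Let $S$ be a square of large side $r$, and let $L_1,\dots,L_\nu$ be the members of a covering that meet $S$.
Divide $S$ into the Voronoi cells $V_i$ of their centers.
If several members have the same center, only one of them receives the cell.
Let $k_i$ be the number of sides of $V_i$, with $k_i=|V_i|=0$ for the members that have no cell of positive area.
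We have $V_i\subseteq B(x_i,1+\eta)$, and Proposition \ref{res_enclosing} applied to the cells gives $\sum k_i\leq6\nu$.
Hence the numbers
\[d_i=I+\frac{k_i-6}5-|V_i|\]
satisfy $\sum d_i\leq\nu I-r^2$.

Fix a small absolute constant $\sigma>0$.
Call $L_i$ \emph{good} if $V_i$ is a hexagon whose vertices are within $\sigma$ of those of a regular hexagon inscribed in $B(x_i,1)$, and \emph{bad} otherwise.
A convex $k$-gon in $\B$ has area at most $\frac k2\sin\frac{2\pi}k$, with equality only if it is regular and inscribed.
Moreover,
\[\frac k2\sin\frac{2\pi}k\leq\frac{3\sqrt3}2+\frac{k-6}5-\frac1{50}\qquad\text{for }k\geq3,\ k\neq6.\]
By compactness there is $c>0$, depending only on $\sigma$, such that for all small $\eta$ every bad member has $d_i\geq c$.
Every good member has $d_i\geq-C\eta$.

Call a vertex $p$ of the cells \emph{regular} if its distance to $\partial S$ exceeds $5$ and all members with center in $B(p,2)$ are good.
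Exactly three cells meet at a regular vertex, because their angles are close to $2\pi/3$.
Call them $V_1,V_2,V_3$.
We claim that
\begin{equation}
\label{eq_common_point}
L_1\cap L_2\cap L_3\cap B(p,20\eta)\neq\emptyset.
\end{equation}

Write $x_j=p+\varrho w_j$, where $1-\sigma\leq\varrho\leq1+\eta$ and $w_1,w_2,w_3$ are unit vectors whose mutual angles are within $C\sigma$ of $2\pi/3$.
Since $V_j$ contains $B(x_j,\sqrt3/2-C\sigma)$, the center of any other good member is at distance at least $\sqrt3-C\sigma$ from each $x_j$.
On the other hand, every point of $B(p,3/2)$ is within $\sqrt7/2+C\sigma$ of some $x_j$.
So no other member has its center in $B(p,3/2)$.
It follows that $L_1,L_2,L_3$ cover the triangle with vertices $p+20\eta w_j$.

Let $y=p+20\eta(\lambda w_j+(1-\lambda)w_l)$ with $1/2\leq\lambda\leq1$.
Then $(y-p)\cdot w_j\geq4\eta$, and for small $\eta$
\[|y-x_j|^2\leq\varrho^2-8\eta\varrho+400\eta^2\leq(1-\eta)^2.\]
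Thus $L_j$ contains the two half-sides of the triangle adjacent to its $j$-th vertex.
The Knaster--Kuratowski--Mazurkiewicz lemma now yields \eqref{eq_common_point}.

Move every regular vertex to a point of the corresponding set \eqref{eq_common_point}, keeping the sides straight.
Only good cells change, the area of each changes by at most $C\eta$, and the total area is preserved.
Let $d_i'$ be the new value of $d_i$.
Call a good member \emph{perfect} if its six vertices are regular.
The new cell of a perfect member is a convex hexagon contained in that member, so $d_i'\geq0$.

Let $b$ be the number of bad members.
A good member that is not perfect has its center within $7$ of $\partial S$, or within $4$ of the center of a bad member.
Good cells have area greater than $2$, so there are at most $C(r+b)$ such members, and each has $d_i'\geq-C\eta$.
If $\eta$ is small compared with $c$, we obtain
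\begin{equation}
\label{eq_covering_defect}
\sum_{L_i\text{ perfect}}d_i'+\frac c2\,b\leq\nu I-r^2+Cr.
\end{equation}
The left-hand side is non-negative.
Choosing $S$ by (b) and letting $r\to\infty$ proves that $\vartheta(L)\geq|L|/I$.

If the lower density equals $|L|/I$, the right-hand side of \eqref{eq_covering_defect} is at most $Cr$ for these squares.
Then at most $Cr$ members fail to be perfect.
For any fixed $\ell$, averaging as in the previous proof gives a disc $B(z,\ell)\subseteq S$ that contains only centers of perfect members, and for which the sum of the corresponding $d_i'$ is at most $1/\ell$.
Translate $z$ to the origin and let $\ell\to\infty$ along a subsequence.
The new cells converge to a tiling by maximal hexagons of the limit members.
\end{proof}

From now on we fix a rational number $\eta_0\in(0,1/200)$ such that Propositions \ref{res_packing} and \ref{res_covering} apply to all $\eta_0$-round bodies.

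\section{Hexagonal tiles of equal area}
\label{sec_tiles}

The area of a polygon is an affine function of the horizontal coordinates of its vertices.
For this reason, the vertical edges of a honeycomb can be tilted independently about their midpoints without changing the area of any cell.
We store the colours of a Wang tiling in these tilts.

Let $W$ be a finite set of Wang tiles with colour set $\Gamma$.
A \emph{symbol} is a pair consisting of a \emph{position} in $(\Z/4\Z)^2$ with odd coordinate sum, and a colour in $\Gamma$.
We identify the symbols with distinct positive integer powers of $2$, the largest being $M$, and we denote the position of a symbol $c$ by $\bar c$.
A quadruple of symbols $\tau=(w,e,n,s)$ is \emph{admissible} if there is $z\in(\Z/4\Z)^2$ such that
\begin{equation}
\label{eq_positions}
\bar w=z-(1,0),\quad \bar e=z+(1,0),\quad \bar n=z+(0,1),\quad \bar s=z-(0,1),
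\end{equation}
and, in case both coordinates of $z$ are even, the colours of $w,e,n,s$ are the west, east, north and south colours of a tile of $W$.
The four entries of an admissible quadruple are distinct.
The number of admissible quadruples is
\begin{equation}
\label{eq_N0}
N_0=4\,\#W+4\,(\#\Gamma)^4.
\end{equation}

Let $\varepsilon$ and $a$ satisfy
\begin{equation}
\label{eq_parameters}
0<\varepsilon\leq\frac1{100M^2},\qquad \Big|a-\frac{\sqrt3}2\Big|\leq\varepsilon^2.
\end{equation}
For any quadruple of symbols $\tau=(w,e,n,s)$, let $H(\tau)$ be the hexagon with consecutive vertices
\begin{gather*}
(a-\varepsilon e,-\tfrac12),\qquad (a+\varepsilon e,\tfrac12),\qquad (-\varepsilon n,1),\\
(-a+\varepsilon w,\tfrac12),\qquad (-a-\varepsilon w,-\tfrac12),\qquad (\varepsilon s,-1).
\end{gather*}
It is convex, its angles are within $3^\circ$ of $120^\circ$, and it tends to a regular hexagon inscribed in $\B$ as $\varepsilon\to0$.
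Its horizontal chords at heights $\pm\frac12$ have lengths $2a\pm\varepsilon(e-w)$.
They cut it into a trapezoid of area $2a$ and two triangles of total area $a$.
Hence
\begin{equation}
\label{eq_equal_area}
|H(\tau)|=3a\qquad\text{for every }\tau.
\end{equation}

Suppose that a tiling by $W$ is given.
Draw it with squares of side $2$ centered at the points of $2\Z^2$, so that the midpoints of the sides are the points $(i,j)\in\Z^2$ with $i+j$ odd.
Let $c(i,j)$ be the symbol formed by the residue of $(i,j)$ and the colour of that side.
Then the hexagons
\begin{equation}
\label{eq_honeycomb}
H\big(c(i-1,j),\,c(i+1,j),\,c(i,j+1),\,c(i,j-1)\big)+\big(ia,\tfrac32j\big),\qquad i+j\text{ even},
\end{equation}
have admissible quadruples.
They tile the plane, since they are the cells of a honeycomb in which the vertical edge with midpoint $(ia,\frac32j)$, for $i+j$ odd, has been given the endpoints $(ia,\frac32j)\pm(\varepsilon c(i,j),\frac12)$.
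There are no other tilings:

\begin{proposition}
\label{res_decoding}
Every tiling of the plane by congruent copies of the hexagons $H(\tau)$, with $\tau$ admissible, is congruent to the tiling \eqref{eq_honeycomb} associated with some tiling by $W$.
If the former has a period, so does the latter.
\end{proposition}
\begin{proof}
All angles lie between $117^\circ$ and $123^\circ$, so no sum of them equals $180^\circ$, and a sum equal to $360^\circ$ has three terms.
Thus the tiling is side-to-side and three tiles meet at each vertex.

The sides of $H(w,e,n,s)$ are of three kinds.
Up to sign, their vectors are as follows:
\[
\begin{array}{lll}
\text{medium:} & \text{right }(2\varepsilon e,1), & \text{left }(2\varepsilon w,1);\\[2pt]
\text{long:} & \text{upper right }(a+\varepsilon(e+n),-\frac12), & \text{lower left }(a+\varepsilon(w+s),-\frac12);\\[2pt]
\text{short:} & \text{upper left }(a-\varepsilon(w+n),\frac12), & \text{lower right }(a-\varepsilon(e+s),\frac12).
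\end{array}
\]
By \eqref{eq_parameters}, the squared length is less than $1$ for a short side, lies in $[1,1+\varepsilon/25]$ for a medium side, and exceeds $1+\varepsilon$ for a long side.
So the kind of an edge of the tiling is determined by its length.

We first remove the reflections and rotations.
Consecutive sides of a tile have different kinds, so the three edges at a vertex have three different kinds.
Their cyclic order around the vertex determines the cyclic order of the kinds along the boundary of each of the three tiles, and it gives the same order for all three.
A reflection reverses this order.
Hence, after an isometry of the whole plane, we may assume that no tile is reflected and that one tile is a translate of some $H(\tau)$.

In the table, the vector of a long or short side is determined by its length.
Therefore the rotations applied to two tiles with a common long or short side differ by $0$ or $\pi$.
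Two tiles with a common medium side both share a long or short side with a third tile.
It follows that every tile is a translate of some $\pm H(\tau)$.
Since
\[-H(w,e,n,s)=H(e,w,s,n),\]
every tile is a translate of $H(w,e,n,s)$, where either $(w,e,n,s)$ or $(e,w,s,n)$ is admissible.
Give the tile the sign $\kappa=1$ in the first case and $\kappa=-1$ in the second.
By \eqref{eq_positions},
\begin{equation}
\label{eq_sign}
\bar n-\bar e=\bar w-\bar s=\kappa(-1,1),\qquad \bar n-\bar w=\bar e-\bar s=\kappa(1,1).
\end{equation}

Next we compare neighbours.
Let $H(w,e,n,s)+x$ be a tile.
Let $H(w',e',n',s')+x'$ and $H(w'',e'',n'',s'')+x''$ be the tiles across its upper right and upper left sides.
The three edges at their common vertex give
\[e+n=w'+s',\qquad w+n=e''+s'',\qquad w'=e''.\]
A sum of two distinct powers of $2$ determines the summands, so $w'=e''$ belongs to $\{e,n\}\cap\{w,n\}=\{n\}$.
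Consequently
\begin{equation}
\label{eq_matching}
w'=e''=n,\quad s'=e,\quad s''=w,\quad x'=x+(a,\tfrac32),\quad x''=x+(-a,\tfrac32).
\end{equation}

By \eqref{eq_sign} and \eqref{eq_matching}, neighbouring tiles have the same sign.
After a half-turn of the plane, if necessary, all quadruples are admissible.
By \eqref{eq_matching} a translate of the tiling has the form \eqref{eq_honeycomb} for some symbols $c(i,j)$.
By \eqref{eq_sign} the difference $\bar c(i,j)-(i,j)$ is constant modulo $4$, and a further translation makes it zero.
The tiles with $i$ and $j$ even then carry tiles of $W$ with matching colours.

Finally, a period of \eqref{eq_honeycomb} maps medium edges to medium edges with the same tilt.
It is therefore of the form $(ia,\frac32j)$, where $(i,j)$ is a period of $c$.
Since the symbols record positions, $(i,j)\in4\Z^2$, and $(i,j)$ is a period of the Wang tiling.
\end{proof}

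\section{Second-order expansion of the area of hexagons at $K_t$}
\label{sec_second_order}

Fix $N$, $m=3N$ and $t$ as in Definition \ref{def_Kt}.
We have $\B\subseteq K_t\subseteq(1+t)\B$.
The boundary of $K_t$ touches the inner circle in the $6N$ directions $j\pi/m$, and the outer circle in the $6N$ directions $(j+\frac12)\pi/m$.
Because $m$ is a multiple of $3$, both sets of directions are invariant under rotation by $\pi/3$.

The extremal hexagons of a disc are exactly the regular ones.
It follows that $K_t$ has exactly $N$ minimal hexagons $P_1^0,\dots,P_N^0$ and exactly $N$ maximal hexagons $Q_1^0,\dots,Q_N^0$.
Here $P_j^0$ is circumscribed about $\B$ with normals $u(\varphi_{ij})$, and $Q_j^0$ has vertices $(1+t)u(\psi_{ij})$, where
\[\varphi_{ij}=\frac{i\pi}3+\frac{j\pi}m,\qquad \psi_{ij}=\varphi_{ij}+\frac{\pi}{2m},\qquad i\in\Z/6\Z.\]
We show that these hexagons can be deformed at will, provided that their areas stay equal.

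\begin{proposition}
\label{res_realization}
For every $\beta>0$ there is $\gamma>0$ with the following property.
Let $P_j$ and $Q_j$, for $1\leq j\leq N$, be hexagons whose vertices are within $\gamma$ of those of $P_j^0$ and $Q_j^0$ respectively, and assume that
\[|P_1|=\dots=|P_N|,\qquad |Q_1|=\dots=|Q_N|.\]
Then there is a trigonometric polynomial $g$ of degree at most $4m$, with coefficients of modulus less than $\beta$, such that $h_t+g$ is the support function of a convex body $K$ of positive curvature, and:
\begin{enumerate}
\item The minimal hexagons of $K$ are exactly $P_1,\dots,P_N$. Their sides touch $K$ at their midpoints.
\item The maximal hexagons of $K$ are exactly $Q_1,\dots,Q_N$. The tangent to $K$ at each vertex is parallel to the diagonal joining the two adjacent vertices.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $K$ have support function $h$ and radial function $\rho$.
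The circumscribed hexagon with normal angles $\varphi=(\varphi_i)$ has area
\[\mathcal A_K(\varphi)=\sum_i\frac{2h(\varphi_i)h(\varphi_{i+1})-\big(h(\varphi_i)^2+h(\varphi_{i+1})^2\big)\cos(\varphi_{i+1}-\varphi_i)}{2\sin(\varphi_{i+1}-\varphi_i)}.\]
The inscribed hexagon with vertices $q_i=\rho(\psi_i)u(\psi_i)$ has area
\[\mathcal I_K(\psi)=\frac12\sum_i\rho(\psi_i)\rho(\psi_{i+1})\sin(\psi_{i+1}-\psi_i).\]

We recall the classical first variations.
As $\varphi_i$ varies, the $i$-th side of the circumscribed hexagon has normal velocity $h'(\varphi_i)-x\cdot u'(\varphi_i)$ at the point $x$.
If this side has length $l_i$ and midpoint $y_i$, then
\begin{equation}
\label{eq_first_variation}
\frac{\partial\mathcal A_K}{\partial\varphi_i}=l_i\big(h'(\varphi_i)-y_i\cdot u'(\varphi_i)\big),\qquad
\frac{\partial\mathcal I_K}{\partial\psi_i}=\frac12\det\Big(\frac{dq_i}{d\psi_i},\,q_{i+1}-q_{i-1}\Big).
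\end{equation}
So the critical points are characterized by the tangency conditions in (1) and (2).

Now take $K=K_t$.
We have $h_t(\varphi_{ij}+\xi_i)=1+tm^2\xi_i^2+O(\xi_i^4)$, the sides of $P_j^0$ have length $2/\sqrt3$, and $\mathcal A_\B(\varphi)=\sum\tan\frac{\varphi_{i+1}-\varphi_i}2$.
Hence
\begin{multline}
\label{eq_second_A}
\mathcal A_{K_t}\big((\varphi_{ij}+\xi_i)_i\big)=|P_j^0|+\frac1{3\sqrt3}\sum_i(\xi_{i+1}-\xi_i)^2\\
+\frac{2tm^2}{\sqrt3}\sum_i\xi_i^2+O(|\xi|^3).
\end{multline}
At the angles $\psi_{ij}$ we have $\rho=1+t$ and $\rho'=0$.
The radius of curvature there is $1+t-2tm^2<\rho$, so $\rho''=-\mu$ for some $\mu>0$.
Hence
\begin{multline}
\label{eq_second_I}
\mathcal I_{K_t}\big((\psi_{ij}+\xi_i)_i\big)=|Q_j^0|-\frac{\sqrt3}8(1+t)^2\sum_i(\xi_{i+1}-\xi_i)^2\\
-\frac{\sqrt3}4(1+t)\mu\sum_i\xi_i^2+O(|\xi|^3).
\end{multline}
In both formulas the last sum comes from the oscillation, and it makes the quadratic form definite.

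Let $K$ have support function $h_t+g$, where $g$ has degree at most $4m$.
As the coefficients of $g$ tend to $0$, the curvature stays positive, and the functions $\mathcal A_K,\mathcal I_K$ converge to $\mathcal A_{K_t},\mathcal I_{K_t}$ in $C^2$ near the points above.
By \eqref{eq_second_A}, there are fixed open balls $U_j$ about the points $(\varphi_{ij})_i$ on which $\mathcal A_K$ is strictly convex for all small $g$.
In particular, each $U_j$ contains at most one critical point of $\mathcal A_K$.

As $g\to0$, the minimal hexagons of $K$ stay bounded, and each of their limits is a minimal hexagon of $K_t$.
So for small $g$, every minimal hexagon of $K$ has its normal angles in some $U_j$.
All its sides touch $K$, and therefore it corresponds to the unique critical point in $U_j$.
By \eqref{eq_second_I}, the analogous statement holds for maximal hexagons.

It remains to choose $g$ so that the given hexagons are critical.
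To each side of each $P_j$ associate the pair $(\theta,y)$, where $u(\theta)$ is its outer normal and $y$ is its midpoint.
To each vertex $y$ of each $Q_j$ associate the pair $(\theta,y)$, where $u(\theta)$ is perpendicular to the diagonal joining the adjacent vertices and points from that diagonal towards $y$.
For these $12N=4m$ pairs we impose
\begin{equation}
\label{eq_interpolation}
g(\theta)=y\cdot u(\theta)-h_t(\theta),\qquad g'(\theta)=y\cdot u'(\theta)-h_t'(\theta).
\end{equation}
We also impose $g(\pi/(4m))=0$.

As $\gamma\to0$, the nodes $\theta$ tend to the $4m$ distinct multiples of $\pi/(2m)$ modulo $2\pi$, and the right-hand sides of \eqref{eq_interpolation} tend to $0$.
A non-zero trigonometric polynomial of degree at most $4m$ has at most $8m$ zeros, counted with multiplicity.
Thus our system of $8m+1$ linear equations in $8m+1$ coefficients is invertible, also at the limiting nodes, and its solution $g$ tends to $0$ with $\gamma$.

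By \eqref{eq_interpolation}, each $y$ is the boundary point of $K$ with outer normal $u(\theta)$.
Hence $P_j$ is circumscribed, $Q_j$ is inscribed, and by \eqref{eq_first_variation} both are critical.
For small $\gamma$, it follows that every minimal hexagon of $K$ is one of the $P_j$, and every maximal hexagon is one of the $Q_j$.
Extremal hexagons exist and the areas in each family are equal, so all of them are extremal.
\end{proof}

We can now construct the counterexample.

\begin{proof}[Proof of Theorem \ref{res_main}]
Let $W$ be an aperiodic set of Wang tiles, and take any $N\geq N_0$.
Let $\tau_1,\dots,\tau_N$ be admissible quadruples, of which the first $N_0$ form the complete list.
Fix $t<\min\{\eta_0/2,1/(2m^2)\}$.
Choose $\beta$ so small that the bodies produced by Proposition \ref{res_realization} are $\eta_0$-round, and let $\gamma$ be the corresponding tolerance.

Take $a=\sqrt3/2$.
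If $\varepsilon$ is small enough, there are rotated copies $P_j$ of $\frac2{\sqrt3}H(\tau_j)$ and $Q_j$ of $(1+t)H(\tau_j)$ whose vertices are within $\gamma$ of those of $P_j^0$ and $Q_j^0$.
By \eqref{eq_equal_area}, Proposition \ref{res_realization} applies and gives a convex body $K$.
For fixed $N$, this body tends to $\B$ in $C^\infty$ as $t,\beta\to0$.

Since $W$ admits a tiling, copies of the $P_j$ tile the plane as in \eqref{eq_honeycomb}, and so do copies of the $Q_j$.
Move a copy of $K$ along with each tile.
This gives a packing of density $|K|/A(K)$ and a covering of density $|K|/I(K)$.
By Theorem \ref{res_classical} and Proposition \ref{res_covering},
\begin{equation}
\label{eq_densities}
\delta(K)=\frac{|K|}{A(K)},\qquad \vartheta(K)=\frac{|K|}{I(K)}.
\end{equation}

Suppose that a densest packing has a period $v$.
By Proposition \ref{res_packing} there is a tight packing with period $v$.
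Its tiles are congruent to the $P_j$, so by Proposition \ref{res_decoding} the tiling is similar to one of the form \eqref{eq_honeycomb}.
We claim that the packing determines the tiling.
Members in non-adjacent tiles are disjoint.
Members in adjacent tiles touch at the midpoint of the common side, and that side lies on their common tangent.
Hence the tile of a member is bounded by its tangent lines at the points where it touches other members, which proves the claim.
So $v$ is a period of the tiling, and by Proposition \ref{res_decoding} some tiling by $W$ has a period.
This is a contradiction.

Suppose now that a thinnest covering has a period $v$.
By Propositions \ref{res_covering} and \ref{res_decoding} there is a tight covering with period $v$, whose tiling is similar to one of the form \eqref{eq_honeycomb}.
Members with non-adjacent tiles have centers more than $5/2$ apart, so they are disjoint.
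Three pairwise adjacent tiles have a common vertex $y$.
By Proposition \ref{res_realization}, the outer normals of the three members at $y$ are the inner normals of the triangle spanned by the three vertices adjacent to $y$.
These vectors positively span the plane, so $y$ is the only common point of the three members.
Thus the tile of a member is the convex hull of those of its points that lie in two other members.
Again $v$ is a period of the tiling, which is impossible.
\end{proof}

\section{Polygons and the limit as $m\to\infty$}
\label{sec_limit}

When the frequency is much larger than the number of tiles, all the hexagons that we need fit in a narrow range of orientations.
This produces examples close to a regular hexagon.

\begin{proof}[Proof of Theorem \ref{res_polygons}]
Let $W$ be the aperiodic set of \cite{JR}.
By \eqref{eq_N0}, $N_0=44+1024=1068$.
For $N\geq N_0$, take $K$, $P_j$ and $Q_j$ from the proof of Theorem \ref{res_main}, and put
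\[L=\bigcap_{j\leq N_0}P_j,\qquad L'=\operatorname{conv}\bigcup_{j\leq N_0}Q_j.\]
These polygons have at most $6N_0=6408$ sides, and $L'\subseteq K\subseteq L$.

Copies of $P_1,\dots,P_{N_0}$ tile the plane, so $\delta(L)\geq|L|/A(K)$.
Conversely, given a packing of $L$, choose a copy of $K$ inside each member.
This gives a packing of $K$, and multiplies the upper density by $|K|/|L|$.
By \eqref{eq_densities} we get $\delta(L)=|L|/A(K)$, and every densest packing of $L$ produces a densest packing of $K$.
If the packing of $L$ has a period $v$, we make the choice for one member in each orbit of $\Z v$ and extend it by translation.
The packing of $K$ then has period $v$ as well.
Hence no densest packing of $L$ has a period.

In the same way, enlarging the members of a covering by $L'$ to copies of $K$ shows that $\vartheta(L')=|L'|/I(K)$, and that no thinnest covering by $L'$ has a period.

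Finally let $N\to\infty$, with $t,\gamma\to0$.
For $j\leq N_0$ the angles $j\pi/m$ tend to $0$.
So $P_1,\dots,P_{N_0}$ and $L$ converge to one regular hexagon, while $Q_1,\dots,Q_{N_0}$ and $L'$ converge to another.
Therefore $\delta(L)=|L|/|P_1|\to1$ and $\vartheta(L')=|L'|/|Q_1|\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{res_undecidable}]
Let $W$ be any finite set of Wang tiles.
A \emph{candidate} consists of rational numbers $\varepsilon,a$ satisfying \eqref{eq_parameters}, a finite list $\tau_1,\dots,\tau_N$ of admissible quadruples in which each one appears, and linear similarities $T_1,\dots,T_N$ with rational matrices and the same positive determinant.
Put $P_j=T_jH(\tau_j)$ and $L=\bigcap_{j\leq N}P_j$.
Then $L$ is a convex polygon with rational vertices.
Call the candidate \emph{successful} if $L$ is $\eta_0$-round and its minimal hexagons are exactly the $P_j$.
This is a first-order statement about real numbers with rational coefficients, so it can be decided by Tarski's algorithm \cite{Tarski}.

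A successful candidate exists.
Indeed, choose $N\geq N_0$ so large that the regular $6N$-gon $\bigcap_jP_j^0$ is $\eta_0/2$-round, and fix $t$.
Rotations with rational matrices are dense among all rotations.
Multiply suitable ones by a common rational number close to $2/\sqrt3$, and take $\varepsilon$ small.
In this way the $P_j$ are as close to the $P_j^0$ as we wish.
Then $L$ is $\eta_0$-round, and Proposition \ref{res_realization}, with $Q_j=Q_j^0$, gives a body $K$ whose minimal hexagons are the $P_j$.
Since $K\subseteq L\subseteq P_j$ for all $j$, the polygon $L$ has the same minimal hexagons.

Thus, by enumerating the candidates, we can compute a successful one from $W$, together with the rational number $q=|L|/|P_1|=|L|/A(L)$.
If $W$ admits a tiling, then copies of the $P_j$ tile the plane and $\delta(L)\geq q$.
If $\delta(L)\geq q$, then by Theorem \ref{res_classical} a densest packing of $L$ has upper density $q$, and Propositions \ref{res_packing} and \ref{res_decoding} give a tiling by $W$.
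An algorithm for the inequality $\delta(L)\geq q$ would therefore decide whether $W$ admits a tiling, contradicting \cite{Berger}.

For coverings, put $Q_j=T_jH(\tau_j)$ and $L=\operatorname{conv}\bigcup_{j\leq N}Q_j$.
Call the candidate successful if $L$ is $\eta_0$-round and its maximal hexagons are exactly the $Q_j$.
One exists by the same argument, with $N$ large, $t$ small, $Q_j$ close to $Q_j^0$, and the inclusions $Q_j\subseteq L\subseteq K$.
By \eqref{eq_honeycomb} and Propositions \ref{res_covering} and \ref{res_decoding}, the inequality $\vartheta(L)\leq|L|/|Q_1|$ holds if and only if $W$ admits a tiling.
\end{proof}

\end{document}
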